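\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sn}[1]{[\![\,#1\,]\!]}
\newcommand{\Sn}[1]{\Big[\!\!\Big[\,#1\,\Big]\!\!\Big]}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Asymmetric exclusion under diffusive scaling in $d\ge 2$]
{Diffusive hydrodynamics of asymmetric exclusion processes in $d\ge 2$
from arbitrary initial profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite range asymmetric exclusion processes on the torus in
dimension $d\ge 2$, started from any sequence of measures which has a
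density profile. In the diffusive time scale the profile is
instantaneously averaged along the drift, and then follows a parabolic
equation with a smooth diffusion coefficient. At positive times, the
relative entropy with respect to the corresponding product measure is
negligible compared with the volume.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

In the exclusion process, particles perform continuous time random walks
with a common jump law $p(\cdot)$, and every jump to an occupied site is
cancelled. The Bernoulli product measures are stationary. On a torus of
side $N$, and in times of order $N$, the density of particles follows
the entropy solution of
\begin{equation}
\label{burgers}
\partial_t\rho + q\cdot\nabla\chi(\rho)=0\;,
\end{equation}
where $\chi(\alpha)=\alpha(1-\alpha)$ and $q=\sum_z z\,p(z)$ is the drift
\cite{r}.

Viscous corrections to (\ref{burgers}) were obtained in $d\ge3$ through
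the incompressible limit \cite{emy} and through a first order expansion
\cite{loy}. They can also be seen by waiting until times of order $N^2$,
when mass starts to move across the drift. This was done in \cite{bkl}
for zero range processes, which are gradient, and by Landim, Sued and
Valle \cite{lsv} for exclusion processes, which in general are not. The
theorem of \cite{lsv} states that the density converges to the solution
of a nonlinear parabolic equation. It is subject to three restrictions,
and we remove all of them.

\smallskip
\noindent{\bf (a) The dimension.} As observed in \cite{lsv}, the problem
makes sense for $d\ge2$. The proof given there needs $d\ge 3$, because it
rests on the fluctuation--dissipation equation solved in \cite{ly},
\cite{lov}. In $d=2$ the diffusivity along the drift is infinite
\cite{lqsy}, \cite{y2}. Moulard \cite{mo} recently found the scaling limit
of the equilibrium fluctuations in $d=2$, assuming that the antisymmetric
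part of $p$ is supported on a line. This is the case in which the current
across the drift is a gradient; it excludes, for instance,
$p(e_1)=p(e_2)=1/2$. We solve the fluctuation--dissipation equation for
the currents orthogonal to $q$ in every $d\ge2$, with no such assumption,
and we show that the resulting coefficient is $C^\infty$ on $[0,1]$.

\smallskip
\noindent{\bf (b) The initial profile.} In \cite{lsv} the profile is
constant along the drift and bounded away from $0$ and $1$, and the proof
uses a smooth solution of the limit equation. It is argued heuristically
in \cite[Section 2]{lsv} that a general profile should be averaged along
the drift at once. We prove this for every measurable profile.

\smallskip
\noindent{\bf (c) The initial state.} In \cite{lsv} the initial law has
entropy $o(N^d)$ with respect to a product measure. We only require a law
of large numbers at time $0$, so that deterministic configurations are
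allowed. The entropy estimate is nevertheless shown to hold at all
positive times.

\smallskip
The main difficulty is (a). We use the dual representation of the
generator on finite subsets of $\bb Z^d$, as in \cite{lov}, \cite{lsv}.
Instead of grading a set by its cardinality $n$, we grade it by
$n+\log R$, where $R$ measures its spatial extent. A Hardy inequality
shows that the asymmetric part of the generator couples the levels near
$K$ with strength at most of order $\sqrt K$, even in $d=2$. It follows
that finite dimensional approximations of the corrector converge at a
stretched exponential rate. The hydrodynamic limit is then derived by the
entropy method \cite{gpv} in its nongradient form \cite{v}. For (b) we use
an identity of Goldman, Josien and Otto \cite{gjo} for the Burgers
equation. For (c) we use the logarithmic Sobolev inequality, following an
idea of Kosygina \cite{k}.

\section{Notation and Results}
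\label{sec2}

Let $d\ge2$. Let $p$ be a probability on $\bb Z^d\setminus\{0\}$ which
vanishes for $|z|>r$ and whose support generates the group $\bb Z^d$. The
last condition, tacit in \cite{lsv}, says that the system does not split
into independent systems on sublattices. Put
$$
s(z)=\frac{p(z)+p(-z)}2\;,\quad b(z)=\frac{p(z)-p(-z)}2\;,\quad
\sigma_{i,j}=\sum_z p(z)\,z_iz_j\;.
$$
Thus $|b|\le s$, $q=\sum_z z\,b(z)$, and $\sigma$ is positive definite.

Let $\bb T_N^d=(\bb Z/N\bb Z)^d$. The exclusion process $\eta_t$ on
$\mc X_N=\{0,1\}^{\bb T_N^d}$ has generator
$$
(L_Nf)(\eta)=\sum_{x,z}p(z)\,\eta(x)[1-\eta(x+z)]\,
(\nabla_{x,x+z}f)(\eta)\;,
$$
where $(\nabla_{x,y}f)(\eta)=f(\eta^{x,y})-f(\eta)$ and $\eta^{x,y}$ is
$\eta$ with the values at $x$ and $y$ interchanged. We write $L$ for the
same operator on $\bb Z^d$, $S^N_t$ for the semigroup of $N^2L_N$, and
$\tau_x$ for the translation which sends $\eta(y)$ to $\eta(x+y)$. The
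Bernoulli measure of density $\alpha$ is $\nu_\alpha$, and
$\nu^N_{\rho(\cdot)}$ is the product measure on $\mc X_N$ with density
$\rho(x/N)$ at $x$. For a local function $h$, let
$\tilde h(\alpha)=E_{\nu_\alpha}[h]$.

The empirical measure is
$\pi^N(\eta)=N^{-d}\sum_x\eta(x)\delta_{x/N}$, and
$\pi^N_t=\pi^N(\eta_{tN^2})$. We denote by $\la\pi,G\ra$ the integral of
$G$ with respect to $\pi$, and identify a function $\rho$ on $\bb T^d$
with the measure $\rho(u)du$. Probability measures $\mu_N$ on $\mc X_N$
are \emph{associated to} a measurable profile $\rho_0:\bb T^d\to[0,1]$ if
$\la\pi^N,G\ra\to\la\rho_0,G\ra$ in $\mu_N$-probability for every
continuous $G$.

Let $P$ be the average along the drift,
$$
(PG)(u)=\lim_{S\to\infty}\frac1S\int_0^S G(u+yq)\,dy\;.
$$
It is the convolution with the Haar measure of the closure of $\bb Rq$ in
$\bb T^d$, and so it acts on measures as well. It retains the Fourier
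modes orthogonal to $q$. In particular, $PG=G$ if and only if
$q\cdot\nabla G=0$.

The hydrodynamic equation is
\begin{equation}
\label{pde}
\partial_t\rho=\sum_{i,j}\partial_{u_i}\big(a_{i,j}(\rho)\,
\partial_{u_j}\rho\big)\;,\qquad \rho(0,\cdot)=P\rho_0\;.
\end{equation}
Let $\mc A(\alpha)=\int_0^\alpha a(\beta)d\beta$ and
$\nabla^2G:\mc A=\sum_{i,j}\mc A_{i,j}\,\partial^2_{u_i,u_j}G$. A
\emph{weak solution} on $[0,T]$ is a function $\rho$ in
$L^2(0,T;H^1(\bb T^d))$, with values in $[0,1]$, such that for all smooth
$G$ and all $t\le T$
\begin{equation}
\label{weak}
\la\rho(t),G\ra=\la P\rho_0,G\ra+\int_0^t\!\!\int_{\bb T^d}
\nabla^2G:\mc A(\rho(t'))\,du\,dt'\;.
\end{equation}

\begin{theorem}
\label{t1}
Let $d\ge2$. There is a $C^\infty$ function $a$ on $[0,1]$, with values in
the symmetric matrices and with $a\ge\sigma/2$, for which the following
holds. Let $\rho_0:\bb T^d\to[0,1]$ be measurable and let the initial laws
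$\mu_N$ be associated to $\rho_0$. Then (\ref{pde}) has a unique weak
solution $\rho$, and for all $0<t_0<T$ and all continuous $G$,
$$
\sup_{t_0\le t\le T}\big|\la\pi^N_t,G\ra-\la\rho(t),G\ra\big|
\longrightarrow0\quad\text{in probability.}
$$
If $PG=G$, one may take $t_0=0$.
\end{theorem}

Here $a=(\sigma+\Gamma+\Gamma^{\rm T})/2$, where $\Gamma$ is defined in
(\ref{gamma}). The solution satisfies $P\rho(t)=\rho(t)$, so only the
restriction of the quadratic form $a$ to $q^\perp$ matters. For $d\ge3$
this restriction is the one found in \cite{lsv}. For $v\perp q$, the
correction $v\cdot\Gamma(\alpha)v$ lies between two positive multiples of
$\chi(\alpha)$, unless $b$ is supported in $v^\perp$, in which case it
vanishes. Both facts are checked after Lemma \ref{smooth}. The case $q=0$
is allowed; then $P$ is the identity and we are in the setting of
\cite{x}, \cite{su}.

Denote by $H_N(\mu\,|\,\nu)=\int\log(d\mu/d\nu)\,d\mu$ the relative
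entropy.

\begin{theorem}
\label{t2}
In the setting of Theorem \ref{t1}, assume that $0<\int\rho_0\,du<1$. Then,
for every $t>0$,
$$
H_N\big(\mu_NS^N_t\,\big|\,\nu^N_{\rho(t,\cdot)}\big)=o(N^d)\;.
$$
\end{theorem}

Both theorems are proved in Section \ref{sec4}, from the estimates of
Section \ref{sec3} and from Theorem \ref{fd}. Sections \ref{sec5} and
\ref{sec6}, which contain the proof of Theorem \ref{fd}, do not use the
results of Sections \ref{sec3} and \ref{sec4}.

\section{Entropy estimates}
\label{sec3}

This section collects the consequences of the bound on the entropy
production. Let $\nu$ be the uniform measure on $\mc X_N$ and let $f^N_t$
be the density of $\mu_NS^N_t$ with respect to $\nu$. The Dirichlet form
of a density $f$ is
$$
D_N(f)=\frac14\sum_{x,z}s(z)\int\big(\nabla_{x,x+z}\sqrt f\,\big)^2d\nu\;.
$$
Since the support of $s$ generates $\bb Z^d$, it is comparable to the
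nearest neighbor form. Every probability on $\mc X_N$ has density at most
$2^{N^d}$, and the time derivative of $H_N(\mu_NS^N_t|\nu)$ is at most
$-2N^2D_N(f^N_t)$, see \cite[Appendix 1]{kl}. Hence this entropy decreases
in time, and
\begin{equation}
\label{prod}
\int_0^\infty D_N(f^N_t)\,dt\le N^{d-2}\;.
\end{equation}

Fix $T>0$ and let $\bar\mu_N=T^{-1}\int_0^T\mu_NS^N_t\,dt$. By convexity,
its density has Dirichlet form at most $N^{d-2}/T$. Under such a bound the
one and two blocks estimates (\cite{gpv}, \cite{kov},
\cite[Chapter 5]{kl}) state that, for every local function $h$,
$$
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\int N^{-d}\sum_x\tau_x
\Big|\mathop{\rm Av}_{|y|_\infty\le\varepsilon N}\tau_yh-
\tilde h\Big(\mathop{\rm Av}_{|y|_\infty\le\varepsilon N}\eta(y)\Big)\Big|
\,d\bar\mu_N=0\;,
$$
where Av stands for the arithmetic mean.

The set $\mc M$ of positive measures on $\bb T^d$ of mass at most one is
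compact for the weak topology. Let $\dist$ be a metric for it. Until the
end of the proof of Proposition \ref{proj}, we work along a subsequence on
which the law of $\pi^N$ under $\bar\mu_N$ converges. The limit $Q$ is
carried by profiles $\rho:\bb T^d\to[0,1]$. Let
$\pi^N_h=N^{-d}\sum_x(\tau_xh)\,\delta_{x/N}$. The previous display
implies that, for any local functions $h_1,\dots,h_k$,
\begin{equation}
\label{repl}
(\pi^N,\pi^N_{h_1},\dots,\pi^N_{h_k})\ \text{under }\bar\mu_N
\ \Longrightarrow\
(\rho,\tilde h_1(\rho),\dots,\tilde h_k(\rho))\ \text{under }Q\;.
\end{equation}

Let $\varphi_\varepsilon$ be a smooth, even, nonnegative approximation of
the identity. Write $\pi^\varepsilon=\pi^N*\varphi_\varepsilon$ and
$\rho^\varepsilon=\rho*\varphi_\varepsilon$. In this section and the next,
$O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$ with all other parameters
fixed, and are uniform in $\eta$. One jump changes $\pi^\varepsilon$, and
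each of its derivatives, by $O(N^{-d-1})$. For a sequence $U=U_N$ of
functions on $\mc X_N$, define the seminorm
$$
\sn U=\limsup_{N\to\infty}\bb E_{\mu_N}\Big[\sup_{t\le T}\Big|
\int_0^tU(\eta_{t'N^2})\,dt'\Big|\Big]\;.
$$
Clearly $\sn U\le T\limsup_N\int|U|\,d\bar\mu_N$.

\begin{lemma}
\label{ibp}
Let $Y_{x,z}$, for $x\in\bb T^d_N$ and $s(z)>0$, be functions on $\mc X_N$
such that $Y_{x,z}=O(1)$ and
$Y_{x,z}(\eta^{x,x+z})+Y_{x,z}(\eta)=O(N^{-2})$, uniformly in $x$. Put
$U=N^{1-d}\sum Y_{x,z}$ and $W=N^{-d}\sum Y_{x,z}^2$. There is
$C_0=C_0(p)$ such that for every $\gamma>0$, uniformly over densities $f$,
\begin{equation}
\label{static}
\Big|\int Uf\,d\nu\Big|\le C_0\gamma\int Wf\,d\nu
+\gamma^{-1}N^{2-d}D_N(f)+o(1)\;.
\end{equation}
Moreover, $\sn U\le\gamma^{-1}+C_0\gamma T\limsup_N\int W\,d\bar\mu_N$.
\end{lemma}

\begin{proof}
Replacing $Y_{x,z}$ by its odd part under $\eta\mapsto\eta^{x,x+z}$
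changes $U$ and $W$ by $o(1)$. If $Y$ is odd, then
$$
\Big|\int Yf\,d\nu\Big|=\frac12\Big|\int Y\,\nabla_{x,x+z}f\,d\nu\Big|
\le\Big(\int Y^2f\,d\nu\Big)^{1/2}
\Big(\int(\nabla_{x,x+z}\sqrt f)^2d\nu\Big)^{1/2}.
$$
Summing and using Young's inequality gives (\ref{static}).

The Feynman--Kac bound \cite[Appendix 1, Section 7]{kl}, which does not
require reversibility, reads
$$
\log\bb E_\nu\Big[\exp\int_0^tV(\eta_{t'N^2})dt'\Big]\le
t\,\sup_f\Big\{\int Vf\,d\nu-N^2D_N(f)\Big\}\;.
$$
For $V=\gamma N^d(\pm U-C_0\gamma W)$ the right side is at most $o(N^d)$,
by (\ref{static}). Since $\mu_N\le2^{N^d}\nu$, for each $t\le T$
$$
\bb P_{\mu_N}\Big[\int_0^t(\pm U-C_0\gamma W)(\eta_{t'N^2})\,dt'
>\gamma^{-1}\Big]\le2^{N^d}e^{-N^d+o(N^d)}\;.
$$
As $U=O(N)$, a union bound over a grid of times of mesh $N^{-2}$ gives the
second assertion.
\end{proof}

\begin{lemma}
\label{energy}
$Q$ is carried by $H^1(\bb T^d)$, and
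$E_Q[\Vert\nabla\rho\Vert_{L^2}^2]<\infty$.
\end{lemma}

\begin{proof}
Fix $z$ with $s(z)>0$ and let
$\Theta=\varphi_\varepsilon*(z\cdot\nabla\pi^\varepsilon)$. Take
$Y_{x,z}=\Theta(x/N)[\eta(x+z)-\eta(x)]$, and $Y_{x,z'}=0$ for $z'\ne z$.
A summation by parts gives
$U=\Vert z\cdot\nabla\pi^\varepsilon\Vert^2_{L^2}+o(1)$, while
$W\le\Vert z\cdot\nabla\pi^\varepsilon\Vert^2_{L^2}+o(1)$. Apply
(\ref{static}) to $\bar\mu_N$ with $\gamma=1/(2C_0)$. We get
$E_Q[\Vert z\cdot\nabla\rho^\varepsilon\Vert^2_{L^2}]\le4C_0/T$ for every
$\varepsilon$. Since these vectors $z$ span $\bb R^d$, the lemma follows.
\end{proof}

In the time scale $N$ the measure $\bar\mu_N$ is almost stationary, so $Q$
is a stationary statistical solution of (\ref{burgers}). By Lemma
\ref{energy} it has no shocks. The next lemma shows that this forces the
profiles to be constant along the drift. The computation is the modified
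K\'arm\'an--Howarth--Monin identity of \cite{gjo}.

\begin{lemma}
\label{flat}
$Q$-almost surely, $q\cdot\nabla\rho=0$. Moreover, for each
$\varepsilon>0$,
\begin{equation}
\label{slow}
\lim_{N\to\infty}\int\Vert NL_N\pi^\varepsilon\Vert_\infty\,d\bar\mu_N=0\;.
\end{equation}
\end{lemma}

\begin{proof}
Write $\partial=q\cdot\nabla$. Let
$j_i=\sum_zp(z)z_i\,\eta(0)[1-\eta(z)]$, so that $\tilde j_i=q_i\chi$. By
Taylor's formula,
\begin{equation}
\label{euler}
NL_N\pi^\varepsilon=-\sum_i\pi^N_{j_i}*\partial_{u_i}\varphi_\varepsilon
+O(N^{-1})\;.
\end{equation}
Fix $y\in\bb R$. For a function $g$ on $\bb T^d$ put $g_y(u)=g(u+yq)$ and
$\delta g=g_y-g$. Let
$F=\frac12\int|\delta\pi^\varepsilon|\,\delta\pi^\varepsilon\,du$. Since
$F$ is bounded, Dynkin's formula gives $\int NL_NF\,d\bar\mu_N=O(N^{-1})$.
Since $x\mapsto x|x|/2$ has the Lipschitz derivative $|x|$,
$$
NL_NF=\int|\delta\pi^\varepsilon|\;\delta(NL_N\pi^\varepsilon)\,du
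+O(N^{-d-1})\;.
$$
Let $N\to\infty$, using (\ref{repl}) and (\ref{euler}). Then let
$\varepsilon\to0$, using Lemma \ref{energy}. We obtain
\begin{equation}
\label{khm}
E_Q\Big[\int|\delta\rho|\;\partial\{\chi(\rho_y)-\chi(\rho)\}\,du\Big]=0\;.
\end{equation}
Now $\chi(\rho_y)-\chi(\rho)=\delta\rho+(\delta\rho)^2
-2\rho_y\,\delta\rho$. The first two terms produce exact derivatives in
(\ref{khm}). Hence the integral over $\bb T^d$ equals
\begin{align*}
-\int\rho_y\,\partial(|\delta\rho|\delta\rho)\,du
-2\int|\delta\rho|\,\delta\rho\;\partial\rho_y\,du
&=-\int|\delta\rho|\,\delta\rho\;\partial\rho_y\,du\\
&=-\frac13\frac d{dy}\int|\rho_y-\rho|^3du\;.
\end{align*}
These steps are legitimate because $\rho$ is bounded and in $H^1$. Thus
$E_Q[\int|\rho_y-\rho|^3du]$ does not depend on $y$. It vanishes at $y=0$,
which proves the first assertion. By (\ref{repl}) and (\ref{euler}), the
limit in (\ref{slow}) is
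$E_Q[\Vert\varphi_\varepsilon*\partial\chi(\rho)\Vert_\infty]=0$.
\end{proof}

The last lemma bounds the microscopic entropy by the macroscopic one, in
the spirit of \cite{k}. Let
$\mathsf h(\alpha)=\alpha\log(2\alpha)+(1-\alpha)\log(2-2\alpha)$.

\begin{lemma}
\label{lsi}
Let the measures $f_N\,d\nu$ be associated to a profile $\varrho$, and
assume that $D_N(f_N)\le C_1N^{d-2}$. Then
$\limsup_NN^{-d}H_N(f_N\,d\nu\,|\,\nu)\le\int\mathsf h(\varrho)\,du$.
\end{lemma}

\begin{proof}
Consider the uniform measure on the configurations of a cube of side
$\ell$ with a given number of particles. By \cite{y1}, \cite{leey}, every
density $f$ with respect to it satisfies
$E[f\log f]\le C\ell^2\sum_{|x-y|=1}E[(\nabla_{x,y}\sqrt f)^2]$, where $C$
depends only on $d$.

Fix an integer $k$. Divide $\bb T_N^d$ into $k^d$ cubes of side
$\ell=\lfloor N/k\rfloor$ and $O(N^{d-1})$ remaining sites. Let
$\Omega(\eta)$ be the set of configurations which have as many particles
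as $\eta$ in each cube and agree with $\eta$ on the remaining sites. The
inequality above tensorizes, so it holds on each $\Omega(\eta)$. The mean
of $f_N$ on $\Omega(\eta)$ is at most $1/\nu(\Omega(\eta))$. Therefore
$$
H_N(f_N\,d\nu\,|\,\nu)\le C\ell^2D_N(f_N)
-\int\log\nu(\Omega(\eta))\,f_N(\eta)\,\nu(d\eta)\;.
$$
The first term is at most $CC_1k^{-2}N^d$. By Stirling's formula,
$-N^{-d}\log\nu(\Omega(\eta))$ is, up to $o(1)$, the mean over the cubes
of $\mathsf h$ evaluated at the density of the cube. By Jensen's
inequality, the limit of its expectation is at most
$\int\mathsf h(\varrho)du$. It remains to let $k\to\infty$.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}
\label{sec4}

Let $\Gamma$ be the matrix of Theorem \ref{fd}, extended to a smooth
bounded function on $\bb R$, and let
$a=(\sigma+\Gamma+\Gamma^{\rm T})/2$. For $v\perp q$, the antisymmetric
part of the current in the direction $v$ is
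\begin{equation}
\label{wv}
w_v=\frac12\sum_zb(z)\,(v\cdot z)\,[\eta(z)-\eta(0)]^2\;.
\end{equation}
We first close the equation for test functions which are constant along
the drift.

\begin{proposition}
\label{close}
If $G$ is smooth and $PG=G$, then
$$
\lim_{\varepsilon\to0}\Sn{N^2L_N\la\pi^N,G\ra
-\int\nabla^2G:\mc A(P\pi^\varepsilon)\,du}=0\;.
$$
\end{proposition}

\begin{proof}
Write $p=s+b$. In the terms containing $b$, use the trapezoidal rule
$G(u+z/N)-G(u)=(2N)^{-1}z\cdot\{\nabla G(u)+\nabla G(u+z/N)\}+O(N^{-3})$.
Since $\nabla G\perp q$, we get
$$
N^2L_N\la\pi^N,G\ra=\frac12\la\pi^N,\nabla^2G:\sigma\ra
+\sum_vN^{1-d}\sum_x(v\cdot\nabla G)(x/N)\,\tau_xw_v+O(N^{-1})\;,
$$
where $v$ runs over an orthonormal basis of $q^\perp$. We claim that for
$v\perp q$ and smooth $H$,
\begin{equation}
\label{claim}
\lim_{\varepsilon\to0}\Sn{N^{1-d}\sum_xH(x/N)\,\tau_xw_v
+\int H\;\Gamma(\pi^\varepsilon)v\cdot\nabla\pi^\varepsilon\,du}=0\;.
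\end{equation}
Take $H=v\cdot\nabla G$, sum over $v$ and integrate by parts. This gives
the proposition with $\pi^\varepsilon$ in place of $P\pi^\varepsilon$, and
the difference is negligible because $P\rho=\rho$ under $Q$.

To prove (\ref{claim}), fix $\delta>0$. Theorem \ref{fd} provides a
decomposition (\ref{fd1}) of $w_v$ for each $\alpha\in[0,1]$. Once the
local functions are fixed, the strict inequalities (\ref{fd2}) persist for
nearby densities. By compactness, there are finitely many decompositions
$(f^i,h^i,g^i_z)$ and a smooth partition of unity $\{\phi_i\}$ of $\bb R$
such that the $i$-th decomposition satisfies (\ref{fd2}) at every
$\alpha\in[0,1]$ with $\phi_i(\alpha)>0$. Let
$\Theta^i=H\phi_i(\pi^\varepsilon)$ and $\Theta^i_x=\Theta^i(x/N)$. Since
$\sum_i\Theta^i=H$, the first term in (\ref{claim}) equals $U_1+U_2+U_3$,
where
\begin{gather*}
U_1=-N^{1-d}\sum_{i,x}\Theta^i_x\,\tau_xLf^i\;,\qquad
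U_2=N^{1-d}\sum_{i,j,x}\Theta^i_x\,\tau_x(\tau_{e_j}h^i_j-h^i_j)\;,\\
U_3=N^{1-d}\sum_{i,x,z}\Theta^i_x\,\tau_xg^i_z\;.
\end{gather*}
In what follows, $C$ depends neither on $\delta$ nor on $\varepsilon$.

\smallskip
\noindent{\bf Step 1.} Let $F=N^{-1-d}\sum_{i,x}\Theta^i_x\,\tau_xf^i$.
Then $F=O(N^{-1})$, and one jump changes $F$ by $O(N^{-d-1})$. The
quadratic variation of the Dynkin martingale of $F$ has mean $O(N^{-d})$,
and so $\sn{N^2L_NF}=0$. Only finitely many jumps affect $\tau_xf^i$. The
product rule thus gives
$$
N^2L_NF=-U_1+N^{-d}\sum_{i,x}(NL_N\Theta^i_x)\,\tau_xf^i+O(N^{-d})\;.
$$
Moreover,
$NL_N\Theta^i=H\phi_i'(\pi^\varepsilon)\,NL_N\pi^\varepsilon
+O(N^{-d-1})$. By (\ref{slow}), $\sn{U_1}=0$.

\smallskip
\noindent{\bf Step 2.} A summation by parts shows that
$U_2=-\sum_{i,j}\la\pi^N_{h^i_j},\partial_{u_j}\Theta^i\ra+O(N^{-1})$. By
(\ref{repl}) and Lemma \ref{energy}, the seminorm of
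$U_2+\int H\,\Gamma(\pi^\varepsilon)v\cdot\nabla\pi^\varepsilon du$ is at
most
$$
T\,E_Q\Big[\,\Big|\int H\Big\{\sum_i\phi_i(\rho^\varepsilon)\,
(\tilde h^i)'(\rho)\cdot\nabla\rho
+\Gamma(\rho^\varepsilon)v\cdot\nabla\rho^\varepsilon\Big\}du\Big|\,\Big]\;.
$$
As $\varepsilon\to0$, this converges to the same expression with $\rho$ in
place of $\rho^\varepsilon$. Since $\nabla\rho\perp q$, only the
projection of $(\tilde h^i)'$ on $q^\perp$ contributes. By (\ref{fd2}),
the limit is at most $C\delta$.

\smallskip
\noindent{\bf Step 3.} Lemma \ref{ibp} applies to
$Y_{x,z}=\sum_i\Theta^i_x\,\tau_xg^i_z$. By convexity,
$Y_{x,z}^2\le\Vert H\Vert_\infty^2\sum_i
\phi_i(\pi^\varepsilon(x/N))\,\tau_x(g^i_z)^2$. Hence, by (\ref{repl}) and
(\ref{fd2}),
$$
\limsup_{\varepsilon\to0}\limsup_{N\to\infty}\int W\,d\bar\mu_N
\le\Vert H\Vert^2_\infty\,\delta^2\;.
$$
The choice $\gamma=1/\delta$ gives
$\limsup_{\varepsilon\to0}\sn{U_3}\le C\delta$. Since $\delta$ is
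arbitrary, (\ref{claim}) follows.
\end{proof}

\begin{proposition}
\label{proj}
Equation (\ref{pde}) has a unique weak solution $\rho$. It belongs to
$C([0,T];L^2)$ and satisfies $P\rho(t)=\rho(t)$. Along the full sequence,
\begin{equation}
\label{conv}
\bb E_{\mu_N}\Big[\sup_{t\le T}\dist(P\pi^N_t,\rho(t))
+\int_0^T\dist(\pi^N_t,\rho(t))\,dt\Big]\longrightarrow0\;.
\end{equation}
\end{proposition}

\begin{proof}
A weak solution has its time derivative in $L^2(0,T;H^{-1})$, so it is
continuous in $L^2$. Uniqueness follows from the classical $L^1$ argument.
Let $w=\rho-\bar\rho$ be the difference of two solutions and let
$\beta(x)=(x^2+\delta^2)^{1/2}$. Since $a$ is Lipschitz and uniformly
elliptic,
\begin{align*}
\frac d{dt}\int\beta(w)\,du&=-\int\beta''(w)\,\nabla w\cdot
\big\{a(\rho)\nabla w+[a(\rho)-a(\bar\rho)]\nabla\bar\rho\big\}\,du\\
&\le C\int\beta''(w)\,w^2\,|\nabla\bar\rho|^2du
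\;\le\; C\delta\int|\nabla\bar\rho|^2du\;.
\end{align*}
Integrating in time and letting $\delta\to0$, we find $w=0$.

The Dynkin martingale of $\la\pi^N_t,G\ra$ has variance $O(N^{-d})$. If
$G$ is smooth and $PG=G$, Proposition \ref{close} therefore shows that
$$
\sup_{t\le T}\Big|\la P\pi^N_t-P\pi^N_0,G\ra-\int_0^t\!\!\int
\nabla^2G:\mc A(P\pi^N_{t'}*\varphi_\varepsilon)\,du\,dt'\Big|
$$
vanishes in mean as $N\to\infty$ and then $\varepsilon\to0$. This
expression does not change when $G$ is replaced by $PG$, so the same is
true for all smooth $G$. For large $N$, the integrand is bounded by a
constant independent of $\varepsilon$. Hence the processes $P\pi^N_t$ are
tight in $D([0,T],\mc M)$, and their limit points are carried by
continuous paths of profiles $\rho(t)$ which satisfy (\ref{weak}). For
such a limit point, the law of $\rho(t)$ at an independent uniform time is
the image of $Q$ under $P$, which is $Q$. By Lemma \ref{energy}, $\rho$
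belongs almost surely to $L^2(0,T;H^1)$. It is thus the unique weak
solution.

This proves that the first term of (\ref{conv}) vanishes along our
subsequence. So does the second, because
$\int\dist(\pi^N,P\pi^N)\,d\bar\mu_N\to0$ by Lemma \ref{flat}. Every
subsequence contains one to which this argument applies.
\end{proof}

If $\int\rho_0\,du$ is $0$ or $1$, Theorem \ref{t1} follows from the
conservation of mass. We exclude these cases from now on. The functions
$\rho$ and $1-\rho$ are then nonnegative solutions, with positive mass, of
a uniformly parabolic linear equation in divergence form with bounded
coefficients. By the H\"older estimate and the Harnack inequality
\cite{m}, both are continuous and strictly positive for $t>0$. Let
$\lambda_t=\log\{\rho(t)/(1-\rho(t))\}$, and note that
$P\lambda_t=\lambda_t$. The density $\psi_t$ of $\nu^N_{\rho(t,\cdot)}$
with respect to $\nu$ satisfies
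\begin{equation}
\label{psi}
N^{-d}\log\psi_t=\int\mathsf h(\rho(t))\,du
+\la\pi^N-\rho(t),\lambda_t\ra+o(1)\;.
\end{equation}

\smallskip
\noindent{\bf Proof of Theorem \ref{t2}.} Let $0<\delta<t\le T$. By
(\ref{prod}), (\ref{conv}) and Markov's inequality, there are times
$t_N\in[t-\delta,t]$ such that
$$
D_N(f^N_{t_N})\le3\delta^{-1}N^{d-2}\;,\qquad
\bb E_{\mu_N}\big[\dist(\pi^N_{t_N},\rho(t_N))\big]\to0\;.
$$
Apply Lemma \ref{lsi} along subsequences on which $t_N$ converges. Since
the entropy with respect to $\nu$ decreases in time,
$$
\limsup_{N\to\infty}N^{-d}H_N(\mu_NS^N_t\,|\,\nu)\le
\max_{t-\delta\le t'\le t}\int\mathsf h(\rho(t'))\,du\;.
$$
As $\delta\to0$, the right side tends to $\int\mathsf h(\rho(t))du$. By
(\ref{psi}) and the first part of (\ref{conv}),
$N^{-d}\int\log\psi_t\,d(\mu_NS^N_t)$ converges to this same number. The
entropy in the statement is
$H_N(\mu_NS^N_t|\nu)-\int\log\psi_t\,d(\mu_NS^N_t)$, so it is $o(N^d)$.
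\qed

\smallskip
\noindent{\bf Proof of Theorem \ref{t1}.} The case $PG=G$ is contained in
(\ref{conv}). Fix a continuous $G$ and $\delta>0$. By Hoeffding's
inequality, there is $c=c(G,\delta)>0$ such that for each $t>0$ and all
large $N$,
$$
\nu^N_{\rho(t,\cdot)}\big\{|\la\pi^N-\rho(t),G\ra|>\delta\big\}
\le e^{-3cN^d}\;.
$$
The functions $\lambda_t$, $t_0\le t\le T$, are uniformly bounded. We may
thus divide $[t_0,T]$ into finitely many intervals $[t,t_1]$ such that
$|\la\rho(t')-\rho(t),\lambda_t\ra|\le c/2$ and
$|\la\rho(t')-\rho(t),G\ra|\le\delta$ for $t'\in[t,t_1]$. Fix one of them
and let
$$
\Omega_0=\big\{|\la\pi^N-\rho(t),\lambda_t\ra|\le c\big\}\;,\qquad
\Omega_1=\Omega_0\cap\big\{|\la\pi^N-\rho(t),G\ra|>\delta\big\}\;.
$$
By (\ref{conv}), with probability tending to one, $\eta_{t'N^2}\in\Omega_0$
for all $t'\in[t,t_1]$. Let $\mc B$ be the set of paths which start in
$\Omega_0$ and visit $\Omega_1$ before time $TN^2$. It suffices to show
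that $\bb P_{\mu_NS^N_t}[\mc B]\to0$.

The total jump rate is at most $N^d$. The stationary process therefore
visits $\Omega_1$ before time $TN^2$ with probability at most
$(1+TN^{d+2})\,\nu(\Omega_1)$. By (\ref{psi}), for large $N$,
$$
\bb P_{\nu^N_{\rho(t,\cdot)}}[\mc B]\le(1+TN^{d+2})\,
\frac{\max_{\Omega_0}\psi_t}{\min_{\Omega_0}\psi_t}\;
\nu^N_{\rho(t,\cdot)}(\Omega_1)\le e^{-cN^d/2}\;.
$$
By Theorem \ref{t2}, the entropy of $\bb P_{\mu_NS^N_t}$ with respect to
$\bb P_{\nu^N_{\rho(t,\cdot)}}$ is $o(N^d)$. The entropy inequality
concludes the proof. \qed

\section{The fluctuation--dissipation equation}
\label{sec5}

We now decompose the current (\ref{wv}) into a function in the range of
the generator, a gradient and a small remainder. Let $\Pi$ be the
orthogonal projection of $\bb R^d$ on $q^\perp$.

\begin{theorem}
\label{fd}
Let $d\ge2$. There is a $C^\infty$ matrix-valued function $\Gamma$ on
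$[0,1]$, with $\Gamma=\Pi\Gamma\Pi$ and $\Gamma+\Gamma^{\rm T}\ge0$, which
has the following property. For all $\alpha\in[0,1]$, $v\perp q$ and
$\delta>0$, there are local functions $f$, $h=(h_1,\dots,h_d)$ and
$\{g_z: s(z)>0\}$ such that $g_z(\eta^{0,z})=-g_z(\eta)$,
\begin{equation}
\label{fd1}
w_v=-Lf+\sum_{j=1}^d(\tau_{e_j}h_j-h_j)+\sum_zg_z\;,
\end{equation}
and
\begin{equation}
\label{fd2}
\big|\Pi\,\tilde h'(\alpha)+\Gamma(\alpha)v\big|<\delta\;,\qquad
\sum_zE_{\nu_\alpha}[g_z^2]<\delta^2\;.
\end{equation}
\end{theorem}

From now on, unless otherwise stated, $C$ and $c$ are positive constants
which depend only on $p$ and $v$.

\smallskip
\noindent{\bf Duality.} We use the representation of \cite{lov},
\cite{lsv}, written in terms of sets modulo translations. Let
$0<\alpha<1$ and $\chi=\chi(\alpha)$. For a finite $B\subset\bb Z^d$ put
$\Psi_B=\prod_{x\in B}(\eta(x)-\alpha)/\sqrt\chi$. These functions are
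orthonormal in $L^2(\nu_\alpha)$, and $|B|$ is called the degree of
$\Psi_B$. Let $B^{x,y}$ be the image of $B$ under the transposition of $x$
and $y$. From $\Psi_{\{x\}}^2=1+(1-2\alpha)\chi^{-1/2}\Psi_{\{x\}}$ and
\begin{equation}
\label{bzero}
\sum_{x,y\in B}b(y-x)=\sum_{x\in B,\,y\notin B}b(y-x)=0
\end{equation}
one obtains
\begin{equation}
\label{Lpsi}
\begin{split}
L\Psi_B=\sum_{x\in B,\,y\notin B}\Big\{&\big[s(y-x)-(1-2\alpha)b(y-x)\big]
\,[\Psi_{B^{x,y}}-\Psi_B]\\
&+2\sqrt\chi\;b(y-x)\,[\Psi_{B\cup\{y\}}-\Psi_{B\setminus\{x\}}]\Big\}\;.
\end{split}
\end{equation}

Let $\mc E_n$ be the collection of subsets of $\bb Z^d$ with $n$ points,
modulo translations, and let $\mc E=\bigcup_{n\ge2}\mc E_n$. A function on
$\mc E$ is viewed as a translation invariant function of sets, equal to
$0$ on singletons. We write
$\la\mf f,\mf g\ra=\sum_{B\in\mc E}\mf f(B)\mf g(B)$, and $\mb 1_n$ for
the indicator of $\mc E_n$. Define
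\begin{align*}
\mf L_s\mf f(B)&=\sum_{x\in B,\,y\notin B}s(y-x)\,
[\mf f(B^{x,y})-\mf f(B)]\;,\\
\mf L_d\mf f(B)&=\sum_{x\in B,\,y\notin B}b(y-x)\,
[\mf f(B^{x,y})-\mf f(B)]\;,\\
\mf L_+\mf f(B)&=\sum_{x,y\in B}b(y-x)\,\mf f(B\setminus\{y\})\;,\\
\mf L_-\mf f(B)&=-\sum_{x\in B,\,y\notin B}b(y-x)\,\mf f(B\cup\{y\})\;,
\end{align*}
and, for $\theta\in\bb R$,
$$
\mf L=\mf L_\theta=\mf L_s+\cos\theta\;\mf L_d
+\sin\theta\,(\mf L_++\mf L_-)\;.
$$
For a local function $f=\sum_Bf_B\Psi_B$, let $\mf Tf(B)=\sum_xf_{B+x}$,
$B\in\mc E$. If $f$ only has terms of degree at least two, (\ref{Lpsi})
gives
\begin{equation}
\label{inter}
\mf TLf=\mf L_\theta\mf Tf\;,\qquad\text{where }\theta\in[0,\pi]\;,\quad
\cos\theta=1-2\alpha\;.
\end{equation}

A \emph{move} is a triple $(B,x,y)$, modulo translations, with $x\in B$,
$y\notin B$ and $s(y-x)>0$. It leads from $B$ to $B^{x,y}$. The moves make
each $\mc E_n$ an infinite connected graph. Let
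$$
|\nabla\mf f|^2(B)=\frac12\sum_{x\in B,\,y\notin B}s(y-x)\,
[\mf f(B^{x,y})-\mf f(B)]^2\;,\qquad
\Vert\mf f\Vert_1^2=\sum_{B\in\mc E}|\nabla\mf f|^2(B)\;.
$$
Let $\Vert\mf f\Vert_{-1}$ be the supremum of $\la\mf f,\mf g\ra$ over the
finitely supported $\mf g$ with $\Vert\mf g\Vert_1\le1$. By connectedness,
it is finite if $\mf f$ is finitely supported and orthogonal to every
$\mb 1_n$.

The operator $\mf L_s$ is symmetric, $\mf L_d$ is antisymmetric, and
$\mf L_-=-\mf L_+^*$. By (\ref{bzero}), all four annihilate each
$\mb 1_n$. Hence, for finitely supported $\mf f$,
\begin{equation}
\label{coer}
\la\mf f,-\mf L\mf f\ra=\Vert\mf f\Vert_1^2\;,\qquad
\Vert\mf f\Vert_1\le\Vert\mf L\mf f\Vert_{-1}\;,\qquad
\la\mb 1_n,\mf L\mf f\ra=0\;.
\end{equation}

\smallskip
\noindent{\bf The currents.} For $v\perp q$, expanding the square in
(\ref{wv}) gives
\begin{equation}
\label{wexp}
w_v=\frac{1-2\alpha}2\sum_zb(z)(v\cdot z)[\eta(z)-\alpha]
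-\sum_zb(z)(v\cdot z)[\eta(0)-\alpha][\eta(z)-\alpha]\;.
\end{equation}
Thus $\mf Tw_v=-2\chi\,\mf w_v$, where $\mf w_v$ is supported in $\mc E_2$
and $\mf w_v(\{0,z\})=b(z)\,v\cdot z$. Since
$\la\mb 1_2,\mf w_v\ra=q\cdot v/2=0$, we have
$\Vert\mf w_v\Vert_{-1}<\infty$ in every dimension.

\smallskip
\noindent{\bf The size of a set.} Let $B$ have $n\ge2$ points and
barycenter $\bar x$. Put
$$
I(B)=R(B)^2=\sum_{x\in B}|x-\bar x|^2\;,\qquad\Phi(B)=n+\log R(B)\;.
$$
Since $nI$ is the sum of the squared distances over all pairs,
$I\ge(n-1)/2$. The set $\{\Phi\le K\}$ is finite: its elements have at
most $K+1$ points and diameter at most $2e^K$. Let $V_K$ be the space of
functions supported in $\{\Phi\le K\}$. For a move $(B,x,y)$,
\begin{equation}
\label{dI}
I(B^{x,y})-I(B)=2(y-x)\cdot(x-\bar x)+(1-1/n)\,|y-x|^2\;,
\end{equation}
and $0\le I(B\cup\{y\})-I(B)\le(R(B)+r)^2$. Consequently, there is an
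integer $m$ such that $|\Phi(B)-\Phi(B')|\le m$ whenever one of the four
operators has a nonzero matrix element between $B$ and $B'$. We fix
$M=2m+3$. It also follows from (\ref{dI}) that
$|\nabla I|^2\le C(I+n)\le CI$.

Let $\zeta:\bb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to
$0$ on $[1,\infty)$. Put $\zeta_k=\zeta(\Phi-k)$. By the preceding bounds
and the product rule,
\begin{equation}
\label{leib}
|\nabla\zeta_k|\le\frac CR\,\mb 1\{|\Phi-k|\le m+1\}\;,\qquad
|\nabla(\psi\mf f)|\le|\nabla\mf f|+|\mf f|\,|\nabla\psi|
\quad\text{if }|\psi|\le1\;.
\end{equation}
The following estimates are proved in Section \ref{sec6}.

\begin{lemma}
\label{tech}
{\rm (a)} For each $n\ge2$ there are constants $C_n$, $k_n$ such that, for
every $k\ge k_n$ and every function $\mf f$ on $\mc E_n$, some number
$c_k(\mf f)$ satisfies
$$
\sum_{B\in\mc E_n:\,|\Phi-k|\le M-1}\frac{[\mf f-c_k(\mf f)]^2}{R^2}
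\le C_n\sum_{B\in\mc E_n:\,|\Phi-k|<M}|\nabla\mf f|^2\;.
$$

\noindent{\rm (b)} If $\mf f$ is finitely supported, then
$\sum_{B\in\mc E:\,|B|\ge3}\mf f^2/R^2\le C\Vert\mf f\Vert_1^2$.

\smallskip
\noindent{\rm (c)} If $K\ge1$ and $\mf f,\mf g\in V_K$, then
$$
|\la\mf f,\mf L_\pm\mf g\ra|\le C\sqrt K\,\Vert\mf f\Vert_1
\Vert\mf g\Vert_1\;,\qquad
|\la\mf f,\mf L_d\mf g\ra|\le CK\,\Vert\mf f\Vert_1\Vert\mf g\Vert_1\;.
$$

\noindent{\rm (d)} If $K\ge1$ and $\mf f\in V_K$, then for every $k$
$$
|\la\zeta_k\mf f,\mf L_d\mf f\ra|\le C\sqrt K\,
\big\{\Vert\mf f\Vert_1^2+\la R^{-2},\mf f^2\ra\big\}\;.
$$
\end{lemma}

In $d=2$ the graph $\mc E_2$ is recurrent, and (b) fails on it. For this
reason we subtract a constant in degree two before truncating. For
$k\ge k_2$, let
$$
\mc T_k\mf f=\zeta_k\,\{\mf f-c_k(\mf f)\,\mb 1_2\}\;\in V_{k+1}\;,
$$
where $c_k(\mf f)$ is given by (a) for the restriction of $\mf f$ to
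$\mc E_2$. By (\ref{leib}), (a) and (b), for finitely supported $\mf f$,
\begin{equation}
\label{trunc}
\Vert\mc T_k\mf f\Vert_1\le C\Vert\mf f\Vert_1\;.
\end{equation}

\smallskip
\noindent{\bf Finite dimensional approximation.} By (\ref{coer}), there is
a unique $\mf u_K=\mf u_K(\theta,v)$ in $V_K$ such that
$$
\mf r_K:=\mf w_v+\mf L_\theta\mf u_K\quad\text{vanishes on }
\{\Phi\le K\}\;.
$$
It is linear in $v$. Since $\Vert\mf u_K\Vert_1^2=\la\mf w_v,\mf u_K\ra$,
we have $\Vert\mf u_K\Vert_1\le\Vert\mf w_v\Vert_{-1}$. The next result is
the central estimate of the paper. Its proof uses the hole filling device
of elliptic regularity theory \cite{w}.

\begin{proposition}
\label{gal}
For all large $K$ and all $\theta$,
$\Vert\mf r_K\Vert_{-1}\le Ce^{-c\sqrt K}$.
\end{proposition}

\begin{proof}
Write $\mf u=\mf u_K$ and
$$
E(k)=\sum_{B\in\mc E:\,\Phi>k}\Big\{|\nabla\mf u|^2
+\mb 1\{|B|\ge3\}\,\frac{\mf u^2}{R^2}\Big\}\;.
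$$
By Lemma \ref{tech}(b), $E(k)\le C$. Choose $k_0\ge k_2$ such that
$\mf w_v\in V_{k_0}$, and let $k_0\le k\le K-1$. Put
$\bar{\mf u}=\mf u-c_k(\mf u)\mb 1_2$ and
$$
\mf g_k=\mf u-\mc T_k\mf u=(1-\zeta_k)\,\bar{\mf u}+c_k(\mf u)\,\mb 1_2\;.
$$
Since $\mf g_k\in V_K$, we have $\la\mf g_k,\mf r_K\ra=0$. Since $\mf g_k$
is constant on the support of $\mf w_v$, we have
$\la\mf g_k,\mf w_v\ra=0$. Thus $\la\mf g_k,\mf L\mf u\ra=0$ and, by
(\ref{coer}),
$$
\Vert\mf g_k\Vert_1^2=\la\mf g_k,\mf L\mc T_k\mf u\ra
=\la(1-\zeta_k)\bar{\mf u},\,\mf L(\zeta_k\bar{\mf u})\ra\;.
$$
Only sets with $k-m\le\Phi\le k+m+1$ contribute to the last expression. We
may therefore replace $\bar{\mf u}$ in it by
$\mf v=(\zeta_{k+m+1}-\zeta_{k-m-1})\,\bar{\mf u}$, which belongs to
$V_{K+M}$. Both $\mf v$ and $|\nabla\mf v|$ vanish outside
$\{|\Phi-k|\le M-1\}$. By (\ref{leib}) and Lemma \ref{tech}(a) with $n=2$,
$$
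\Vert\mf v\Vert_1^2+\Vert\zeta_k\mf v\Vert_1^2+\la R^{-2},\mf v^2\ra
\le C\Delta\;,\qquad\text{where }\Delta=E(k-M)-E(k+M)\;.
$$
In $\la(1-\zeta_k)\mf v,\mf L(\zeta_k\mf v)\ra$, the contribution of
$\mf L_s$ is at most $C\Delta$. That of $\mf L_\pm$ is at most
$C\sqrt K\Delta$, by Lemma \ref{tech}(c). By antisymmetry,
$\la(1-\zeta_k)\mf v,\mf L_d(\zeta_k\mf v)\ra
=-\la\zeta_k\mf v,\mf L_d\mf v\ra$, and Lemma \ref{tech}(d) bounds this
term by $C\sqrt K\Delta$ as well. On the other hand, $\mf g_k=\mf u$ on
$\{\Phi\ge k+1\}$. Applying Lemma \ref{tech}(b) to $\mf g_k$, we arrive at
\begin{equation}
\label{hole}
E(k+M)\le C\Vert\mf g_k\Vert_1^2\le C\sqrt K\,\{E(k-M)-E(k+M)\}\;.
\end{equation}
Hence $E(k+M)\le(1-c/\sqrt K)\,E(k-M)$ for all $k_0\le k\le K-1$.

Now take $k=K-m-2$. Iterating the last inequality a number of times
proportional to $K$ gives $E(k-M)\le Ce^{-c\sqrt K}$. By (\ref{hole}),
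$\Vert\mf g_k\Vert_1\le Ce^{-c\sqrt K}$, with a smaller $c$.

Let $\mf f$ be finitely supported, and let
$\mf f'=\mc T_{K+m}\mf f-\mc T_{K-1}\mf f\in V_{K+M}$. The function
$\mf r_K$ is orthogonal to $\mb 1_2$ and supported in
$\{K<\Phi\le K+m\}$. On this set $\mf f-\mf f'$ is a multiple of
$\mb 1_2$. Likewise, $\mf r_K-\mf L\mf g_k=\mf w_v+\mf L\mc T_k\mf u$ is
orthogonal to $\mb 1_2$ and supported in $\{\Phi\le K-1\}$. On this set
$\mf f'$ is a multiple of $\mb 1_2$. Therefore, by Lemma \ref{tech}(c) and
(\ref{trunc}),
$$
\la\mf f,\mf r_K\ra=\la\mf f',\mf r_K\ra=\la\mf f',\mf L\mf g_k\ra
\le CK\,\Vert\mf f\Vert_1\,\Vert\mf g_k\Vert_1\;.
$$
This proves the proposition.
\end{proof}

\noindent{\bf The diffusion coefficient.} Define $\Gamma=\Pi\Gamma\Pi$ by
\begin{equation}
\label{gamma}
v'\cdot\Gamma(\alpha)v=4\chi(\alpha)\lim_{K\to\infty}
\la\mf w_{v'},\mf u_K(\theta,v)\ra\;,\qquad\cos\theta=1-2\alpha\;,
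\end{equation}
for $v$, $v'$ in $q^\perp$.

\begin{lemma}
\label{smooth}
The limit in (\ref{gamma}) exists and is a $C^\infty$ function of
$\alpha\in[0,1]$.
\end{lemma}

\begin{proof}
Let $\kappa_K(\theta)=\la\mf w_{v'},\mf u_K(\theta,v)\ra$, for large
integers $K$. By (\ref{coer}) and Proposition \ref{gal},
$\Vert\mf u_{K+1}-\mf u_K\Vert_1\le\Vert\mf r_{K+1}-\mf r_K\Vert_{-1}
\le Ce^{-c\sqrt K}$. Hence
$\Vert\kappa_{K+1}-\kappa_K\Vert_\infty\le Ce^{-c\sqrt K}$.

On the Euclidean space $(V_K,\Vert\cdot\Vert_1)$, the bilinear form
$\la\mf f,-\mf L_\theta\mf g\ra$ is represented by the identity plus an
antisymmetric operator. The inverse of this sum has norm at most one. By
Lemma \ref{tech}(c), each derivative of the sum in $\theta$ has norm at
most $CK$. It follows that $\Vert\kappa_K^{(j)}\Vert_\infty\le C_jK^j$.
Apply the Landau--Kolmogorov inequality
$\Vert F^{(j)}\Vert^2_\infty\le C_j\Vert F\Vert_\infty
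\Vert F^{(2j)}\Vert_\infty$ to $F=\kappa_{K+1}-\kappa_K$. The resulting
bounds are summable in $K$. So $\kappa_K$ converges, with all its
derivatives, to a smooth $2\pi$-periodic function $\kappa$.

Multiplication by $(-1)^{|B|}$ conjugates $\mf L_\theta$ to
$\mf L_{-\theta}$ and fixes $\mf w_v$ and $\mf w_{v'}$. Hence $\kappa$ is
even, and $\kappa(\theta)=\sum_j\hat\kappa_j\cos j\theta$ with rapidly
decreasing coefficients. Now $\cos j\theta$ is the $j$-th Chebyshev
polynomial evaluated at $1-2\alpha$, and its derivatives of any fixed
order are bounded on $[0,1]$ by a power of $j$. The series thus defines a
smooth function of $\alpha$.
\end{proof}

Since $v\cdot\Gamma v=4\chi\lim_K\Vert\mf u_K\Vert_1^2$, we have
$0\le v\cdot\Gamma v\le C\chi$. For large $K$,
$\la\mf w_v,\mf w_v\ra=-\la\mf L^*\mf w_v,\mf u_K\ra
\le C\Vert\mf u_K\Vert_1$, so that $v\cdot\Gamma v\ge c\chi$ unless
$\mf w_v=0$. By (\ref{coer}), the limit (\ref{gamma}) does not change if
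$\mf u_K$ is replaced by any sequence of finitely supported functions
$\mf u$ along which $\Vert\mf w_v+\mf L\mf u\Vert_{-1}\to0$. In $d\ge3$
the coefficient of \cite[Section 5]{lsv} is obtained from such a sequence,
and so it agrees with $a$ on $q^\perp$.

It remains to write the error $\mf r_K$ as a finite sum of odd functions.
Give the move $(B,x,y)$ the weight $s(y-x)/2$, and let $(\cdot,\cdot)$ and
$\Vert\cdot\Vert$ be the weighted $\ell^2$ product and norm on moves. With
$\nabla\mf g(B,x,y)=\mf g(B^{x,y})-\mf g(B)$, we have
$\Vert\nabla\mf g\Vert=\Vert\mf g\Vert_1$. A \emph{flow} is a finitely
supported function $J$ on moves. Define $\nabla^*J$ by
$\la\nabla^*J,\mf g\ra=(J,\nabla\mf g)$.

\begin{lemma}
\label{flow}
If $\mf r$ is finitely supported and orthogonal to every $\mb 1_n$, then
the infimum of $\Vert J\Vert$ over the flows with $\nabla^*J=\mf r$ is at
most $\Vert\mf r\Vert_{-1}$.
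\end{lemma}

\begin{proof}
The squares of both quantities are additive over degrees, so we may work
in a single $\mc E_n$. By connectedness, there is a flow $J_0$ with
$\nabla^*J_0=\mf r$. Let $J_*$ be the element of least norm in the closure
of the affine space of such flows. It is orthogonal to every flow in the
kernel of $\nabla^*$, so its sum along any closed path vanishes. Thus
$J_*=\nabla\mf g$ for a function $\mf g$ with $\Vert\mf g\Vert_1<\infty$.
Let $\mf g^k=\zeta_k\{\mf g-c_k(\mf g)\}$. By (\ref{leib}) and Lemma
\ref{tech}(a), $\limsup_k\Vert\mf g^k\Vert_1\le\Vert\mf g\Vert_1$. Hence
$$
\Vert J_*\Vert^2=(J_0,J_*)=\la\mf r,\mf g\ra
=\lim_{k\to\infty}\la\mf r,\mf g^k\ra
\le\Vert\mf r\Vert_{-1}\Vert J_*\Vert\;,
$$
as required.
\end{proof}

\noindent{\bf Proof of Theorem \ref{fd}.} Let $0<\alpha<1$ and let $K$ be
large. By Proposition \ref{gal} and Lemma \ref{flow}, there is a flow $J$
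with $\nabla^*J=\mf r_K$ and $\Vert J\Vert<\delta$. Choose one set in each
class of $\mc E$, and put
$$
f=-2\chi\sum_{B\in\mc E}\mf u_K(B)\,\Psi_B\;,\qquad
g_z=-\chi\,s(z)\sum_{B\ni0,\,B\not\ni z}J(B,0,z)\,
[\Psi_{B^{0,z}}-\Psi_B]\;.
$$
The second sum is over sets. The function $g_z$ is odd under
$\eta\mapsto\eta^{0,z}$, and
$\sum_zE_{\nu_\alpha}[g_z^2]\le\Vert J\Vert^2<\delta^2$ by orthonormality.

The local function $F=w_v+Lf-\sum_zg_z$ has mean zero. By (\ref{inter}),
$\mf TF=-2\chi(\mf r_K-\nabla^*J)=0$. The part of $F$ of degree at least
two is therefore a combination of differences $\Psi_{B+x}-\Psi_B$. It can
be written as $\sum_j(\tau_{e_j}h^{(2)}_j-h^{(2)}_j)$, where the
$h^{(2)}_j$ only have terms of degree at least two. In particular,
$(\tilde h^{(2)})'(\alpha)=0$.

Write the part of $F$ of degree one as $\sum_xF_x\,[\eta(x)-\alpha]$. By
(\ref{Lpsi}), the part of degree one of $L\Psi_{\{x,x+z\}}$ is
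$2b(z)[\eta(x+z)-\eta(x)]$. In (\ref{wexp}), the function
$b(z)\,v\cdot z$ is even and has sum zero. Hence
$$
\sum_xF_x=0\;,\qquad\sum_x(v'\cdot x)\,F_x
=-4\chi\,\la\mf w_{v'},\mf u_K\ra\quad\text{for }v'\perp q\;.
$$
By the first identity, this part equals
$\sum_j(\tau_{e_j}h^{(1)}_j-h^{(1)}_j)$ for some $h^{(1)}_j$ of degree
one, and then $(\tilde h^{(1)})'=\sum_xx\,F_x$. So $h=h^{(1)}+h^{(2)}$
satisfies (\ref{fd1}). By the second identity and (\ref{gamma}), it
satisfies (\ref{fd2}) if $K$ is large enough.

If $\alpha\in\{0,1\}$, take $f=0$ and any flow $J$ on $\mc E_2$ with
$\nabla^*J=\mf w_v$. Define $g_z$ as above, reading
$[\eta(x)-\alpha][\eta(y)-\alpha]$ for $\chi\Psi_{\{x,y\}}$. The same
argument gives (\ref{fd1}) with $\tilde h'(\alpha)=0$. Since
$\Gamma(\alpha)=0$ and $g_z=0$ $\nu_\alpha$-almost surely, (\ref{fd2})
holds. \qed

\section{Technical bounds}
\label{sec6}

This section contains the proof of Lemma \ref{tech}.

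\subsection{Comparison with the continuum.}
\label{cont}
Fix $n\ge2$. In this subsection constants may depend on $n$. Call
$\mb y=(y_1,\dots,y_{n-1})\in\bb Z^{d(n-1)}$ admissible if
$B(\mb y)=\{0,y_1,\dots,y_{n-1}\}$ has $n$ points. Each class of $\mc E_n$
arises from $n!$ admissible points. For every $\mb y$, choose an
admissible $\mb y^*$ at bounded distance from it, with $\mb y^*=\mb y$ if
$\mb y$ is admissible. Given a function $\mf f$ on $\mc E_n$, let
$\hat{\mf f}$ be the multilinear interpolation on $\bb R^{d(n-1)}$ of
$\mb y\mapsto\mf f(B(\mb y^*))$. On each unit cube of the lattice:
\begin{itemize}
\item for $j=1,2$, the integral of $|\hat{\mf f}|^j$ is comparable to the
sum of $|\hat{\mf f}|^j$ over the vertices;
\item $|\nabla\hat{\mf f}|$ is at most $C\sum|\nabla\mf f|(B(\mb y))$,
where the sum is over the admissible $\mb y$ at bounded distance from the
cube.
\end{itemize}
The first property is the equivalence of norms in finite dimension. For
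the second, two nearby admissible points give sets which differ by a
bounded number of transpositions of bounded range. Since the support of
$s$ generates $\bb Z^d$, each of these is a product of a bounded number of
transpositions $(x,y)$ with $s(y-x)>0$.

\smallskip
\noindent{\bf Proof of Lemma \ref{tech}(a).} The function $R(B(\mb y))$ is
the restriction of a Euclidean norm $\hat R$ on $\bb R^{d(n-1)}$. The
annuli $\{|n+\log\hat R-k|<M-1/2\}$ are dilates of one another, and they
are connected because $d(n-1)\ge2$. Let $c_k(\mf f)$ be the mean of
$\hat{\mf f}$ on the annulus. By Poincar\'e's inequality and scaling,
$\int[\hat{\mf f}-c_k(\mf f)]^2\hat R^{-2}\le C\int|\nabla\hat{\mf f}|^2$
on the annulus, with $C$ independent of $k$. For large $k$, a bounded
displacement changes $\log\hat R$ there by less than $1/2$. The two
properties above then give (a). \qed

\subsection{A Hardy inequality for triples.}
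Let
$$
W_2(B)=\sum_{x,y}\frac1{|x-y|^2}\;,\qquad
W_3(B)=\sum_{x,y,z}\frac1{|x-y|\,|x-z|}\;,
$$
where the sums run over ordered pairs and triples of distinct points of
$B$.

\begin{lemma}
\label{three}
There is $C$ such that for all $n\ge3$ and all finitely supported $\mf f$
on $\mc E_n$, $\la W_3,\mf f^2\ra\le Cn^2\Vert\mf f\Vert_1^2$.
\end{lemma}

Since $W_3\ge n(n-1)(n-2)/(4R^2)$, this implies Lemma \ref{tech}(b).

\begin{proof}
Let $F(y,z)$ be Lipschitz and compactly supported on $\bb R^{2d}$, and let
$\varrho^2=|y|^2+|z|^2$. Since $2d\ge4$, Hardy's inequality gives
$\int F^2\varrho^{-2}\le\int|\nabla F|^2$. The divergence in $y$ of the
field $y/(|y|\varrho)$ is at least $(|y|\varrho)^{-1}-\varrho^{-2}$.
Integrating by parts,
$$
\int\frac{F^2}{|y|\,\varrho}\le\int\frac{F^2}{\varrho^2}
+2\int\frac{|F|\,|\nabla F|}\varrho\le3\int|\nabla F|^2\;.
$$
The same holds with $z$ in place of $y$. As $\varrho\le|y|+|z|$, we get
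$\int F^2/(|y||z|)\le6\int|\nabla F|^2$. By Subsection \ref{cont}, the
choice $F=\hat{\mf f}$ proves the lemma for $n=3$.

For general $n$, define $\phi$ on $\mc E_3$ by
$\phi(A)=\{\sum_{B\supset A}\mf f(B)^2\}^{1/2}$, where the sum is over
sets. Then $\la W_3,\mf f^2\ra=\la W_3,\phi^2\ra$. By the triangle
inequality in $\ell^2$,
$$
[\phi(A^{x,y})-\phi(A)]^2\le\sum_{B\supset A}
[\mf f(B^{x,y})-\mf f(B)]^2\;.
$$
If $x\in A$, only sets with $y\notin B$ contribute. Each move $(B,x,y)$
appears for $\binom{n-1}2$ choices of $A\ni x$. Hence
$\Vert\phi\Vert_1^2\le\binom{n-1}2\Vert\mf f\Vert_1^2$, and the case $n=3$
concludes the proof.
\end{proof}

\subsection{A Hardy inequality for collisions.}
Let $\mc N(B)$ be the number of ordered pairs of distinct points of $B$ at
distance at most $2r$. In $d=2$, estimating each pair separately would
give the next lemma with $K^2$ in place of $K$, which is not enough for
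Proposition \ref{gal}. We treat all pairs at once. The splitting of a
square into a two-body and a three-body term is borrowed from the
many-particle Hardy inequalities of \cite{hhlt}.

\begin{lemma}
\label{coll}
If $K\ge1$ and $\mf f\in V_K$, then
$\la\mc N,\mf f^2\ra\le CK\Vert\mf f\Vert_1^2$.
\end{lemma}

\begin{proof}
For $z\ne0$ let $F(z)=\sum_{B\supset\{0,z\}}\mf f(B)^2$, where the sum is
over sets. The function $F$ is even, so it is a function on $\mc E_2$. It
vanishes for $|z|>2e^K$, and
$$
\la\mc N,\mf f^2\ra=\sum_{0<|z|\le2r}F(z)\;,\qquad
\la W_2,\mf f^2\ra=\sum_{z\ne0}\frac{F(z)}{|z|^2}\;.
$$
Put
$$
Z=\sum_{z,z'\ne0}s(z'-z)\,\frac{|F(z')-F(z)|}{|z|+|z'|}\;\cdot
$$
By Subsection \ref{cont}, $\int|\nabla\hat F|\,(1+|z|)^{-1}dz\le CZ$.
Integration along rays gives, for any weight $\omega\ge0$ and $d\ge2$,
$$
\int_{\bb R^d}\hat F(z)\,\omega(|z|)\,dz\le\int_{\bb R^d}
|\nabla\hat F(z)|\;\frac1{|z|}\int_0^{|z|}t\,\omega(t)\,dt\;dz\;.
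$$
The choices $\omega(t)=(1+t)^{-3}$ and $\omega(t)=(1+t)^{-2}$ yield
\begin{equation}
\label{Z}
\la\mc N,\mf f^2\ra\le CZ\;,\qquad\la W_2,\mf f^2\ra\le CKZ\;.
\end{equation}

On the other hand,
$F(z')-F(z)=\sum_{B\supset\{0,z\}}[\mf f(B^{z,z'})^2-\mf f(B)^2]$.
Therefore
$$
Z\le\sum_{(B,x,x')}s(x'-x)\,\big|\mf f(B^{x,x'})^2-\mf f(B)^2\big|
\sum_{y\in B\setminus\{x\}}\frac1{|x-y|+|x'-y|}\;,
$$
where the first sum is over moves. Factor the difference of squares. The
inner sum does not change when the move is reversed, and so
$$
Z\le2\sum_{(B,x,x')}s(x'-x)\,\big|\mf f(B^{x,x'})-\mf f(B)\big|\;
|\mf f(B)|\sum_{y\in B\setminus\{x\}}\frac1{|x-y|}\;\cdot
$$
Note that
$\sum_{x\in B}\big(\sum_{y\in B\setminus\{x\}}|x-y|^{-1}\big)^2=W_2+W_3$.
By the Schwarz inequality, (\ref{Z}) and Lemma \ref{three} with $n\le K+1$,
$$
Z^2\le8\,\Vert\mf f\Vert_1^2\,\la W_2+W_3,\mf f^2\ra
\le C\,\Vert\mf f\Vert_1^2\,\big\{KZ+K^2\Vert\mf f\Vert_1^2\big\}\;.
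$$
Hence $Z\le CK\Vert\mf f\Vert_1^2$, and the lemma follows from (\ref{Z}).
\end{proof}

\subsection{Estimation of the asymmetric part.}
We can now prove the last two assertions of Lemma \ref{tech}.

\smallskip
\noindent{\bf Proof of Lemma \ref{tech}(c).} Since $b$ is odd,
$$
\la\mf f,\mf L_+\mf g\ra=\frac12\sum_{B\in\mc E}\mf f(B)\sum_{x,y\in B}
b(y-x)\,[\mf g(B\setminus\{y\})-\mf g(B\setminus\{x\})]\;.
$$
The bracket vanishes if $|B|=2$. Otherwise it is, up to sign, the
increment of $\mf g$ along the move $(B\setminus\{y\},x,y)$, and each move
occurs once. By the Schwarz inequality, the sum is bounded by
$\la\mc N,\mf f^2\ra^{1/2}\Vert\mf g\Vert_1$. Lemma \ref{coll} gives the
estimate for $\mf L_+$, and hence for $\mf L_-=-\mf L_+^*$.

For $\mf L_d$, we use that moving all the points of a set by the same
vector is a closed path in $\mc E$. Fix $n\le K+1$. Label the points, so
that each class corresponds to $n!$ vectors $\mb x=(x_1,\dots,x_n)$ with
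distinct entries, modulo translations. Fix $z$ with $b(z)\ne0$. Let
$\nabla_i\mf g(\mb x)$ be the increment of $\mf g$ when $x_i$ is moved to
$x_i+z$, and set it to $0$ if this site is occupied. The contribution of
$n$ and $z$ to $\la\mf f,\mf L_d\mf g\ra$ is $b(z)/n!$ times
\begin{equation}
\label{lab}
\sum_{\mb x}\sum_{i=1}^n\mf f(\mb x)\,\nabla_i\mf g(\mb x)\;.
\end{equation}
Call $\mb y$ sparse if its entries are at mutual distances larger than
$r$. Let $\mb y^i$ be obtained from $\mb y$ by adding $z$ to its first $i$
entries. If $\mb y$ is sparse, each $\mb y^i$ has distinct entries, and
$\sum_i\nabla_i\mf g(\mb y^{i-1})=\mf g(\mb y^n)-\mf g(\mb y)=0$. The
terms of (\ref{lab}) with $\mb x=\mb y^{i-1}$ for a sparse $\mb y$
therefore add up to
$$
\sum_{\mb y\text{ sparse}}\ \sum_{i=1}^n
[\mf f(\mb y^{i-1})-\mf f(\mb y)]\,\nabla_i\mf g(\mb y^{i-1})
=\sum_{\mb y\text{ sparse}}\ \sum_{j<i}
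\nabla_j\mf f(\mb y^{j-1})\,\nabla_i\mf g(\mb y^{i-1})\;.
$$
In absolute value this is at most
$n\,\{\sum_{\mb x,i}(\nabla_i\mf f)^2\}^{1/2}
\{\sum_{\mb x,i}(\nabla_i\mf g)^2\}^{1/2}$. In all the other terms of
(\ref{lab}) we have $\mc N(\mb x)\ge1$. Their sum is bounded by
$\{n\sum_{\mb x}\mc N\mf f^2\}^{1/2}
\{\sum_{\mb x,i}(\nabla_i\mf g)^2\}^{1/2}$. Dividing by $n!$ and summing
over $z$ and $n$, we get
$$
|\la\mf f,\mf L_d\mf g\ra|\le C\big\{K\Vert\mf f\Vert_1
+\sqrt K\,\la\mc N,\mf f^2\ra^{1/2}\big\}\,\Vert\mf g\Vert_1\;.
$$
It remains to apply Lemma \ref{coll}. \qed

\smallskip
\noindent{\bf Proof of Lemma \ref{tech}(d).} Pointwise,
$|\mf f\,\mf L_d\mf f-\frac12\mf L_d(\mf f^2)|\le|\nabla\mf f|^2$. By
antisymmetry,
$$
|\la\zeta_k\mf f,\mf L_d\mf f\ra|\le\Vert\mf f\Vert_1^2
+\tfrac12\la|\mf L_d\zeta_k|,\mf f^2\ra\;.
$$
On each $\mc E_n$, $\zeta_k$ is a function of $I$ whose first two
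derivatives are bounded by $C/I$ and $C/I^2$, uniformly in $n$ and $k$. A
move changes $I$ by a bounded factor, and $|\nabla I|^2\le CI$. Taylor's
formula thus gives $|\mf L_d\zeta_k|\le C\{|\mf L_dI|+1\}/I$.

Multiply the right side of (\ref{dI}) by $b(y-x)$ and sum over $x\in B$
and all $y\in\bb Z^d$. The result is $2q\cdot\sum_{x\in B}(x-\bar x)=0$.
Only the blocked jumps are left:
$$
\mf L_dI(B)=-2\sum_{x,y\in B}b(y-x)\,(y-x)\cdot(x-\bar x)\;.
$$
By the Schwarz inequality, $|\mf L_dI|\le C\sqrt{\mc N}\,R$. Therefore
$$
\la|\mf L_d\zeta_k|,\mf f^2\ra\le
C\,\la\mc N,\mf f^2\ra^{1/2}\,\la R^{-2},\mf f^2\ra^{1/2}
+C\,\la R^{-2},\mf f^2\ra\;,
$$
and Lemma \ref{coll} completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{bkl} O. Benois, A. Koukkous, C. Landim: Diffusive behavior of
asymmetric zero-range processes. J. Stat. Phys. {\bf 87} (1997).

\bibitem{emy} R. Esposito, R. Marra, H.-T. Yau: Diffusive limit of
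asymmetric simple exclusion. Rev. Math. Phys. {\bf 6} (1994).

\bibitem{gjo} M. Goldman, M. Josien, F. Otto: New bounds for the
inhomogenous Burgers and the Kuramoto--Sivashinsky equations. Comm.
Partial Differential Equations {\bf 40} (2015). arXiv:1503.06059.

\bibitem{gpv} M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan: Nonlinear
diffusion limit for a system with nearest neighbor interactions. Comm.
Math. Phys. {\bf 118} (1988).

\bibitem{hhlt} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, A. Laptev,
J. Tidblom: Many-particle Hardy inequalities. J. London Math. Soc.
{\bf 77} (2008). arXiv:math/0608299.

\bibitem{kl} C. Kipnis, C. Landim: {\em Scaling Limits of Interacting
Particle Systems}. Springer, 1999.

\bibitem{kov} C. Kipnis, S. Olla, S. R. S. Varadhan: Hydrodynamics and
large deviation for simple exclusion processes. Comm. Pure Appl. Math.
{\bf 42} (1989).

\bibitem{k} E. Kosygina: The behavior of the specific entropy in the
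hydrodynamic scaling limit. Ann. Probab. {\bf 29} (2001).

\bibitem{lov} C. Landim, S. Olla, S. R. S. Varadhan: On viscosity and
fluctuation-dissipation in exclusion processes. J. Stat. Phys. {\bf 115}
(2004).

\bibitem{loy} C. Landim, S. Olla, H.-T. Yau: First-order correction for
the hydrodynamic limit of asymmetric simple exclusion processes in
dimension $d\ge3$. Comm. Pure Appl. Math. {\bf 50} (1997).

\bibitem{lqsy} C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau:
Superdiffusivity of asymmetric exclusion process in dimensions one and
two. Comm. Math. Phys. {\bf 244} (2004).

\bibitem{lsv} C. Landim, M. Sued, G. Valle: Hydrodynamic limit of
asymmetric exclusion processes under diffusive scaling in $d\ge3$.
arXiv:math/0305398 (2003).

\bibitem{ly} C. Landim, H.-T. Yau: Fluctuation-dissipation equation of
asymmetric simple exclusion processes. Probab. Theory Related Fields
{\bf 108} (1997).

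\bibitem{leey} T.-Y. Lee, H.-T. Yau: Logarithmic Sobolev inequality for
some models of random walks. Ann. Probab. {\bf 26} (1998).

\bibitem{m} J. Moser: A Harnack inequality for parabolic differential
equations. Comm. Pure Appl. Math. {\bf 17} (1964).

\bibitem{mo} Q. Moulard: Superdiffusive invariance principle for the
two-dimensional asymmetric simple exclusion process. arXiv:2610.18847
(2026).

\bibitem{r} F. Rezakhanlou: Hydrodynamic limit for attractive particle
systems on $\bb Z^d$. Comm. Math. Phys. {\bf 140} (1991).

\bibitem{su} M. Sued: Regularity properties of the diffusion coefficient
for a mean zero exclusion process. Ann. Inst. H. Poincar\'e Probab.
Statist. {\bf 41} (2005).

\bibitem{v} S. R. S. Varadhan: Nonlinear diffusion limit for a system with
nearest neighbor interactions II. Pitman Res. Notes Math. Ser. {\bf 283}
(1993).

\bibitem{w} K.-O. Widman: H\"older continuity of solutions of elliptic
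systems. Manuscripta Math. {\bf 5} (1971).

\bibitem{x} L. Xu: {\em Diffusive scaling limit for mean zero asymmetric
simple exclusion processes}. Ph.D. thesis, New York University, 1993.

\bibitem{y1} H.-T. Yau: Logarithmic Sobolev inequality for generalized
simple exclusion processes. Probab. Theory Related Fields {\bf 109}
(1997).

\bibitem{y2} H.-T. Yau: $(\log t)^{2/3}$ law of the two dimensional
asymmetric simple exclusion process. Ann. of Math. {\bf 159} (2004).

\end{thebibliography}

\end{document}
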